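\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Real}{\operatorname{Re}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Ionization energy and radius of molecules]{Ionization energy and radius of pseudo-relativistic and non-relativistic molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ionization energy of a neutral molecule with $M$ nuclei is at least $cM^{-2}$, and that its electron density decays exponentially beyond distance $CM^2$ from the nuclei. The constants are universal: they depend neither on the nuclear charges, nor on the geometry, nor on the fine structure constant. This holds in the full many-body theory and in Hartree-Fock theory, with non-relativistic kinetic energy or with pseudo-relativistic kinetic energy up to the critical coupling. For real nuclear charges the order $M^{-2}$ is optimal. We also show that the least ionization energy of a neutral non-relativistic molecule of radius $R$ is asymptotic to $1/R$. These results come from a quantum version of Earnshaw's theorem, which bounds the screened potential of an arbitrary state by its energy.
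\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The ionization conjecture says that the outer part of an atom stays of the same size, and is bound with the same order of strength, however large the nuclear charge is (see \cite{Si}). Solovej \cite{Sol} proved it in Hartree-Fock theory. Dall'Acqua and Solovej \cite{DS} extended his bounds on the excess charge and the radius, and his upper bound on the ionization energy, to pseudo-relativistic Hartree-Fock atoms. In the many-body theory only bounds depending on the nuclear charge were known for a long time, see \cite{L} and \cite{SSS}. A recent preprint of OpenAI \cite{OA} treats the non-relativistic many-body problem. It bounds the excess charge of a molecule by a constant times the number of nuclei. For neutral \emph{atoms} it also bounds the ionization energy and the radius from above and below.

Here we ask how weakly the last electron of a \emph{molecule} can be bound, and how far out it can be. Zhislin's theorem \cite{Zh} says that the ionization energy of a neutral molecule is positive (see \cite{LS} for Hartree-Fock theory and \cite{LSV} for the pseudo-relativistic model). Its proof places an electron far outside all the others, and it gives no bound that is uniform in the nuclear charges or positions. We know of no such bound in the literature for molecules, nor for pseudo-relativistic many-body atoms.

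We consider $M$ nuclei with real charges $Z_j>0$ at distinct points $R_j\in\R^3$, and put $Z=\sum_jZ_j$. In units where $\hbar=m=e=1$, the Hamiltonian of $n$ electrons is
\begin{equation}\label{ham}
H_n=\sum_{i=1}^n\big(T_i-V(x_i)\big)+\sum_{1\le i<j\le n}\frac1{|x_i-x_j|},\qquad
V(x)=\sum_{j=1}^M\frac{Z_j}{|x-R_j|},
\end{equation}
acting on $\bigwedge^nL^2(\R^3;\C^q)$. The kinetic energy is
\[
T=\alpha^{-1}\big(\sqrt{-\Delta+\alpha^{-2}}-\alpha^{-1}\big)\quad\text{if }0<\alpha\le1,
\qquad T=-\tfrac12\Delta\quad\text{if }\alpha=0 .
\]
We always assume $Z_j\alpha\le2/\pi$ for all $j$. Kato's inequality and a localization around each nucleus then show that $H_n$ is bounded from below. Let $E(n)$ be the ground state energy, either in the many-body theory or in Hartree-Fock theory, and let
\[
I(N)=E(N-1)-E(N)
\]
be the ionization energy. Our first result is the following.

\begin{theorem}\label{main}
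There is a universal constant $c>0$ such that $I(N)\ge cM^{-2}$ for all $1\le N\le Z$.
\end{theorem}

The proof uses no Thomas-Fermi theory and no bound on the excess charge. We fix some notation before stating the other results.

\subsection{Notation}

In the many-body theory $\cQ_n$ is the set of normalized antisymmetric functions in $H^{1/2}(\R^{3n})$, or in $H^1(\R^{3n})$ if $\alpha=0$. In Hartree-Fock theory it is the subset of Slater determinants. With $\cE_n$ the quadratic form of $H_n$, we set
\[
E(n)=\inf\{\cE_n(\Psi):\Psi\in\cQ_n\},\qquad E(0)=0.
\]
All statements hold in both theories unless we say otherwise.

For $\Psi\in\cQ_n$ let $\rho_\Psi$ be the one-particle density and
\[
\varphi_\Psi(x)=V(x)-\int_{\R^3}\frac{\rho_\Psi(x')}{|x-x'|}\,dx'
\]
the screened potential. By $\Ex_\Psi$ we denote the expectation over configurations $(x_1,\dots,x_n)$ with respect to $|\Psi|^2$, summed over spins. The number of electrons of a configuration in a set $A$ is $\mathcal N(A)$. We further write
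\[
\delta(x)=\min_j|x-R_j|,\qquad K_d=\{x:\delta(x)\le d\},\qquad
\omega_n(\ell)=\ell^{-2}+\ell^{-7}+n\alpha^8\ell^{-10}.
\]
Since $Z\alpha\le M$ and $\alpha\le1$,
\begin{equation}\label{omega}
\omega_n(\ell)\le3\ell^{-2}\qquad\text{if } n\le Z\text{ and }\ell\ge M^{1/8}.
\end{equation}
The Newtonian capacity $\capa$ is normalized so that a ball of radius $R$ has capacity $R$. The letters $c$ and $C$ stand for positive universal constants. In particular they do not depend on $q$, $\alpha$, $M$, $n$ or the nuclei.

\subsection{Construction and main results}

Theorem~\ref{main} is a special case of a quantitative form of Zhislin's theorem. Up to a universal error, an electron is bound at least as strongly as it would be by the potential of a conductor that surrounds the nuclei and carries the charge of the remaining ion.

\begin{theorem}[Bound on the ionization energy]\label{capthm}
For $1\le N<Z+1$ and all $d>0$,
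\[
I(N)\ge\frac{Z-N+1}{\capa(K_d)}-C\,\omega_{N-1}(d).
\]
In particular, if $N\le Z$ and the nuclei lie in a ball of radius $R\ge1$, then
\begin{equation}\label{Rlaw}
I(N)\ge R^{-1}-CR^{-4/3}-CM\alpha^7R^{-20/3}.
\end{equation}
\end{theorem}

\begin{theorem}[Bound on the radius]\label{radius}
Let $1\le N\le Z$ and let $\Psi\in\cQ_N$ be a minimizer of $\cE_N$. Then
\[
\int_{\delta(x)\ge r}\rho_\Psi(x)\,dx\le e^{-cr/M}\qquad\text{for all }r\ge CM^2 .
\]
If $M=1$, the integral is at most $Cr^{-3}e^{-cr}$ for all $r>0$.
\end{theorem}

For atoms the last statement says that the radius to the last $\nu$ electrons is at most $C\nu^{-1/3}$. This is the order found in \cite{Sol} and \cite{DS} in Hartree-Fock theory.

The bounds on the ionization energy cannot be improved in general. We call a molecule neutral if $Z$ is an integer and $N=Z$.

\begin{theorem}[Optimality]\label{sharp}
Consider the many-body theory with $\alpha=0$ and $q=2$.
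\begin{enumerate}
\item The infimum of $I(Z)$ over neutral molecules with $M$ nuclei of real charges $Z_j\ge1$ lies between $cM^{-2}$ and $CM^{-2}$.
\item The infimum of $I(Z)$ over neutral molecules with any number of nuclei, of any positive charges, in a ball of radius $R$ is $R^{-1}+O(R^{-4/3})$ as $R\to\infty$.
\end{enumerate}
\end{theorem}

The charges allowed in (1) are those allowed in \cite{OA}. The example for (1) relies on Liang's recent theorem on the helium anion \cite{Li}.

Theorems~\ref{main}--\ref{radius} rest on the following estimate.

\begin{theorem}[Main estimate]\label{mainest}
Let $n\ge0$, $\Psi\in\cQ_n$, $\ell>0$ and $\delta(y_0)\ge\ell$. Then
\begin{equation}\label{pot}
\varphi_\Psi(y_0)\le\cE_n(\Psi)-E(n+1)+C\omega_n(\ell)
\end{equation}
and
\begin{equation}\label{count}
\Ex_\Psi\big[\mathcal N(B(y_0,\ell/2))^2\big]\le C\ell\big(\cE_n(\Psi)-E(n)\big)+C\big(1+\ell\,\omega_n(\ell)\big).
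\end{equation}
\end{theorem}

No relation between $n$ and $Z$ is assumed, and $\Psi$ is arbitrary. In the many-body theory \eqref{pot} is therefore the operator inequality
\[
V(y_0)-\sum_{i=1}^n\frac1{|x_i-y_0|}\le H_n-E(n+1)+C\omega_n(\ell).
\]

We explain the idea. To prove \eqref{pot} one wants to add an electron near $y_0$. The obstacle is the Pauli principle, because nothing is known about the electrons already there. We measure the positions of all electrons in a small random ball, displace them at random, and put them back as disjoint wave packets. This makes room for one more. Away from the nuclei the potential energy of an electron is superharmonic in its position, as in Earnshaw's theorem, so isotropic displacements lower it. With $k$ electrons in a ball of radius $t$ we gain an amount of order $k^2/t$, and the packets cost an amount of order $k^{5/3}/t^2$. The loss is thus bounded independently of $k$.

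The difficulty is at the rim of the ball. There the measured electrons have to move inward, to avoid the unmeasured ones, and we have no control on the force acting on them. We cancel this drift exactly, by correcting the displacement in those random balls in which the same electron is an interior one.

Isotropic averaging is a known tool for classical Coulomb gases. It goes back to an argument of Lieb and was developed by Thoma \cite{Th}. Localization in the number of particles is developed in \cite{Le}. Recording the electrons in a region and replacing them by trial electrons is also a basic step in \cite{OA}, where second moments of local particle numbers are bounded for states whose energy is close to the minimum over \emph{all} particle numbers. Our comparison changes the particle number by at most one, and so it applies to each $n$ separately.

We do not prove an upper bound on the ionization energy or on the excess charge. We also leave open the best power of $M$ in Theorem~\ref{radius}, and the best power in Theorem~\ref{main} when all the charges are integers.

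\section{Prerequisites}

\textit{Localization of the kinetic energy.} For $\alpha>0$ the formula of Lieb and Yau \cite{LY} reads
\[
(u,Tu)=\iint\frac{|u(x+h)-u(x)|^2}{|h|^2}\,k_\alpha(h)\,dh\,dx,\qquad
k_\alpha(h)=\frac{K_2(|h|/\alpha)}{4\pi^2\alpha^3}.
\]
Here $K_2$ is the modified Bessel function. It satisfies $0<K_2(s)\le16s^{-2}e^{-s/2}$, see \cite[Section 2]{DS}. For a bounded real Lipschitz function $f$ define
\[
\lambda_f(x)=\int\frac{|f(x+h)-f(x)|^2}{|h|^2}\,k_\alpha(h)\,dh\quad(\alpha>0),\qquad
\lambda_f=\tfrac12|\nabla f|^2\quad(\alpha=0).
\]
Expanding the squares and using $2|u(x)u(x+h)|\le|u(x)|^2+|u(x+h)|^2$ gives
\begin{equation}\label{ims}
(fu,Tfu)\le\Real(f^2u,Tu)+\int\lambda_f|u|^2 .
\end{equation}
We will also use that $0\le T\le-\frac12\Delta$.

\textit{Newton's theorem.} For positive measures we write
\[
v(\mu,\mu')=\iint|z-z'|^{-1}\mu(dz)\mu'(dz').
\]
Let $\delta_x$ be the Dirac measure at $x$, and let $u_{x,s}$ be the uniform probability measure on the ball $B(x,s)$. If $\mu$ and $\mu'$ are probability measures that are radial about $x$ and $x'$ respectively, then
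\begin{equation}\label{newton}
v(\mu,\mu')\le v(\mu,\delta_{x'})\le\frac1{|x-x'|},\qquad v(u_{x,s},\mu')\le\frac3{2s}.
\end{equation}
The first two inequalities are equalities if $\mu$ and $\mu'$ live on disjoint balls centered at $x$ and $x'$.

\textit{Capacity.} The set $K_d$ is a finite union of closed balls. Its equilibrium measure $\mu_d$ is a probability measure on $\partial K_d\subset\{\delta=d\}$. The potential of $\mu_d$ is at most $1/\capa(K_d)$ everywhere, with equality in the interior of $K_d$. Capacity is monotone and subadditive, so $\capa(K_d)\le Md$. See \cite{La} for these facts.

\section{Away from the nuclei}

In this section we prove Theorem~\ref{mainest}. We take $y_0=0$, so that $V$ is harmonic in $D=B(0,\ell)$. A parameter $0<\theta\le1/400$ will be fixed at a universal value in Lemma~\ref{potlem}. Until then constants that depend on $\theta$ are denoted by $C_\theta$.

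\subsection{Weights and cells}

Put
\[
t(x)=(\ell-|x|)_+,\qquad W(x)=\big(t(x)/\ell\big)^{10},\qquad\nu(dy)=c_0\,\ell^{-10}t(y)^7\,dy,
\]
where the universal constant $c_0$ makes $\nu$ a probability measure. Expressions such as $W/t$ and $W/t^2$ are zero outside $D$.

By subdividing a Whitney decomposition, we partition $D$ into cubes $Q$, called cells, such that
\[
c\,t(x)\le\operatorname{diam}Q\le t(x)/150\qquad\text{for }x\in Q.
\]
Let $t_Q$ and $W_Q$ be the values of $t$ and $W$ at the center of $Q$. Then $\nu(Q)\le CW_Q$. Since $\sum_Qt_Q^3\le C\ell^3$, we have
\begin{equation}\label{cellsum}
\sum_QW_Qt_Q^{-s}\le C\ell^{-s}\qquad\text{for }0\le s\le7.
\end{equation}
For $x\in Q$ the ball $B(x,t(x)/2)$ meets a bounded number of cells. On all of them $t$ and $W$ are comparable to $t_Q$ and $W_Q$. For a configuration $(x_1,\dots,x_n)$ we write $k_Q=\mathcal N(Q)$ and
\[
S=\sum_Q\frac{W_Q}{t_Q}\,k_Q^2,\qquad S_1=\sum_Q\frac{W_Q}{t_Q}\,k_Q\le S .
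\]
From $2k_Qk_{Q'}\le k_Q^2+k_{Q'}^2$ we get
\begin{equation}\label{near}
\sum_{i,j:\ |x_i-x_j|\le t(x_i)/2}\frac{W(x_i)}{t(x_i)}\le CS .
\end{equation}

\subsection{The random ball and the displacements}

The center $y$ of the ball will be distributed according to $\nu$. For $y\in D$ let
\[
b(y)=t(y)/10,\qquad B_y=B(y,b(y)),\qquad B_y^+=B\big(y,(1+\theta)b(y)\big).
\]
Choose functions $\chi_y,\eta_y\ge0$ with $\chi_y^2+\eta_y^2=1$, such that $\chi_y=1$ on $B_y$, $\chi_y=0$ outside $B_y^+$, and both have Lipschitz constant at most $C/(\theta b(y))$.

Fix $x\in D$ and write $t=t(x)$ and $r=r(x)=\theta t$. Let $Y(x)=\{y\in D:x\in B_y^+\}$. For $y\in Y(x)$ we have $|t(y)-t|\le0.11\,t(y)$, and hence
\begin{equation}\label{comp}
0.09\,t\le b(y)\le0.113\,t,\qquad B_y^+\subset B(x,t/2).
\end{equation}
We divide $Y(x)$ into three disjoint parts:
\begin{gather*}
Y_1=\{y:|x-y|\le t/50\},\qquad Y_3=\{y\in Y(x):|x-y|>b(y)-6r\},\\
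Y_2=Y(x)\setminus(Y_1\cup Y_3).
\end{gather*}
Their weights $m_k=\int_{Y_k}\chi_y(x)^2\,\nu(dy)$ satisfy
\begin{equation}\label{weights}
m_1,m_2\ge cW(x),\qquad m_3\le C\theta W(x).
\end{equation}
Indeed, on $Y(x)$ the density of $\nu$ is comparable to $W(x)/t^3$, and $\chi_y(x)=1$ on $Y_1\cup Y_2$. The set $Y_2$ contains the shell $t/50<|x-y|<0.07\,t$. The function $y\mapsto|x-y|-b(y)$ increases with slope at least $0.9$ along rays from $x$, so $Y_3$ has volume at most $C\theta t^3$.

We now define the law $P_{x,y}$ of the point to which an electron found at $x$ is moved.
\begin{itemize}
\item For $y\in Y_1$ let $P_{x,y}=u_{x,t/50}$.
\item For $y\in Y_3$ let $P_{x,y}=u_{x',r}$, where $x'=x+4r(y-x)/|y-x|$. Then $P_{x,y}\le125\,u_{x,5r}$.
\item For $y\in Y_2$ let
\[
P_{x,y}=u_{x,5r}+\frac1{m_2}\int_{Y_3}\big(u_{x,5r}-P_{x,y'}\big)\,\chi_{y'}(x)^2\,\nu(dy').
\]
\end{itemize}
By \eqref{weights}, the last formula defines a probability measure when $\theta$ is small, which we assume. Its second term compensates the inward drift on $Y_3$. In all three cases
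\begin{equation}\label{landing}
P_{x,y}\text{ is carried by }B(y,b(y)-r)\text{ and has density at most }C_\theta t^{-3}.
\end{equation}
For $y\in Y_3$ this uses $|x'-y|\le(1+\theta)b(y)-4r\le b(y)-3r$.

An electron at $x$ will be measured with probability $\chi_y(x)^2$ and left alone otherwise. Its final position then has the law
\[
L_{x,y}=\chi_y(x)^2P_{x,y}+\eta_y(x)^2\delta_x .
\]
For $y\notin Y(x)$, and for $x\notin D$, this is $\delta_x$. Let $L^0_{x,y}$ be defined in the same way, with $P_{x,y}$ replaced by $u_{x,5r}$ for $y\in Y_2\cup Y_3$.

\begin{lemma}\label{kernel}
The probability measure $L^0_{x,y}$ is radial about $x$, and
\begin{equation}\label{iso}
\int L_{x,y}\,\nu(dy)=\int L^0_{x,y}\,\nu(dy).
\end{equation}
Moreover $L_{x,y}\le L^0_{x,y}+e(x,y)\,u_{x,5r}$, where $0\le e\le C$, $e(x,y)=0$ unless $y\in Y_2\cup Y_3$, and
\[
\int e(x,y)\,\nu(dy)\le C\theta W(x).
\]
\end{lemma}

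\begin{proof}
The definition of $P_{x,y}$ on $Y_2$ gives \eqref{iso}. For the second claim take $e=m_3/m_2$ on $Y_2$ and $e=125\chi_y(x)^2$ on $Y_3$, and use \eqref{weights}.
\end{proof}

\subsection{The trial states}

Let
\[
\cU(z_1,\dots,z_m)=-\sum_iV(z_i)+\sum_{i<j}|z_i-z_j|^{-1}
\]
be the classical Coulomb energy. For a configuration $X=(x_1,\dots,x_n)$ and $y\in D$ define
\begin{align*}
\cU_0(X,y)&=\int\cU(z_1,\dots,z_n)\prod_iL_{x_i,y}(dz_i),\\
\cU_1(X,y)&=\int\cU(z_1,\dots,z_n,y)\prod_iL_{x_i,y}(dz_i).
\end{align*}
The index is the number of electrons added.

\begin{lemma}\label{trial}
For $a\in\{0,1\}$ and $y\in D$,
\[
E(n+a)\le\sum_i(\Psi,T_i\Psi)+\int(\lambda_{\chi_y}+\lambda_{\eta_y})\rho_\Psi
+\Ex_\Psi\Big[\cU_a(X,y)+C_\theta\frac{(\mathcal N(B_y^+)+1)^{5/3}}{t(y)^2}\Big].
\]
\end{lemma}

\begin{proof}
For $J\subset\{1,\dots,n\}$ put
\[
\Psi_J=\prod_{i\in J}\chi_y(x_i)\prod_{i\notin J}\eta_y(x_i)\,\Psi .
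\]
Then $\sum_J|\Psi_J|^2=|\Psi|^2$. Fix $J$ and the positions and spins of the electrons in $J$. As a function of the other variables, $\Psi_J$ is almost surely a multiple of some $\Xi\in\cQ_{n-|J|}$, all of whose electrons lie outside $B_y$. This is also true in Hartree-Fock theory. Indeed, fixing one variable in a determinant, or multiplying all its orbitals by the same function, gives a multiple of a determinant.

Choose points $z_i$, $i\in J$, independently with laws $P_{x_i,y}$. If $a=1$, add the point $z_0=y$. Around each $z_i$ take the ball of radius $s_i$, where $s_i$ is the minimum of $r(x_i)$ and half the distance to the nearest other chosen point. For $i=0$ use $b(y)/2$ in place of $r(x_i)$. These balls are disjoint, and by \eqref{landing} they lie in $B_y$. Let $p_i$ be the normalized Dirichlet ground state of the $i$-th ball, with a fixed spin. Then
\[
\Xi\wedge\bigwedge_ip_i\in\cQ_{n+a},
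\]
so the energy of this state is at least $E(n+a)$.

The supports are disjoint. Hence the one-particle density matrix of this state is that of $\Xi$ plus $\sum_i|p_i\rangle\langle p_i|$, and its kinetic energy is at most that of $\Xi$ plus $C\sum_is_i^{-2}$. For the same reason there are no exchange terms involving the $p_i$. By Newton's theorem each $p_i$ interacts with the nuclei, with the electrons of $\Xi$ and with the other packets as a point charge at $z_i$.

We now average over the points $z_i$, integrate over the fixed variables with the weight given by $|\Psi_J|^2$, and sum over $J$. The total weight is one. The Coulomb energies add up to $\Ex_\Psi\,\cU_a(X,y)$. The kinetic energies of the states $\Xi$ add up to
\[
\sum_i\big(\eta_y(x_i)\Psi,T_i\,\eta_y(x_i)\Psi\big)\le\sum_i(\Psi,T_i\Psi)+\int(\lambda_{\chi_y}+\lambda_{\eta_y})\rho_\Psi,
\]
where we added \eqref{ims} for $\chi_y$ and for $\eta_y$ and used $T\ge0$.

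It remains to average $s_i^{-2}$. By \eqref{comp} and \eqref{landing}, two given points are within distance $s$ of each other with probability at most $C_\theta s^3/t(y)^3$. So the nearest neighbor of $z_i$ is within distance $s$ with probability at most $C_\theta|J|s^3/t(y)^3$. Integrating this bound shows that the mean of $s_i^{-2}$ is at most $C_\theta(|J|+1)^{2/3}t(y)^{-2}$. There are at most $|J|+1$ packets, and $|J|\le\mathcal N(B_y^+)$. The claim follows.
\end{proof}

\subsection{The gain in potential energy}

\begin{lemma}\label{potlem}
There is a universal choice of $\theta$ such that, for almost every configuration $X$,
\begin{align}
\int\cU_0(X,y)\,\nu(dy)&\le\cU(X)-cS+CS_1,\label{gain0}\\
\int\cU_1(X,y)\,\nu(dy)&\le\cU(X)-\Big(V(0)-\sum_i\frac1{|x_i|}\Big)-cS.\label{gain1}
\end{align}
\end{lemma}

\begin{proof}
We write $L_i$, $L_i^0$, $e_i$, $t_i$, $W_i$ for the quantities belonging to $x_i$.

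\textit{Step I. The nuclear attraction.} If $x_i\in D$, then by Lemma~\ref{kernel} the measure $\int L_i\,d\nu$ is radial about $x_i$ and is carried by $D$. Since $V$ is harmonic in $D$, the attraction of the $i$-th electron is unchanged on average. If $x_i\notin D$, the electron does not move.

\textit{Step II. The repulsion.} Consider a pair with $t_i\ge t_j$. Put $d_{ij}=|x_i-x_j|$ and
\[
\Delta_{ij}=\int v(L_i,L_j)\,d\nu-d_{ij}^{-1}.
\]

Suppose first that $d_{ij}>t_i/2$. By \eqref{comp} no ball $B_y^+$ contains both points, so for each $y$ at least one of $L_i$, $L_j$ is the Dirac measure at the original position. Hence
\[
v(L_i,L_j)=v(L_i,\delta_{x_j})+v(\delta_{x_i},L_j)-d_{ij}^{-1}.
\]
The right side is affine in $(L_i,L_j)$. Thus \eqref{iso} and \eqref{newton} give $\Delta_{ij}\le0$.

Suppose next that $d_{ij}\le t_i/2$. Lemma~\ref{kernel} and \eqref{newton} give
\[
v(L_i,L_j)\le v(L_i^0,L_j^0)+C(e_i+e_j)d_{ij}^{-1},\qquad v(L_i^0,L_j^0)\le d_{ij}^{-1}.
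\]
Therefore $\Delta_{ij}\le C\theta W_i/d_{ij}$. If $d_{ij}>t_i/150$, this is at most $C\theta W_i/t_i$. If $d_{ij}\le t_i/150$, then for $y\in Y_1(x_i)$ we have the better bound
\[
v(L_i^0,L_j^0)\le\frac{75}{t_i}\le\frac1{2d_{ij}}.
\]
By \eqref{weights} we obtain in this case, for small $\theta$,
\[
\Delta_{ij}\le\frac{-cW_i+C\theta W_i}{d_{ij}}\le-c\,\frac{W_i}{t_i}.
\]
This case includes all pairs lying in the same cell. Summing over the pairs and using \eqref{near}, we find
\begin{equation}\label{pairs}
\sum_{i<j}\Delta_{ij}\le-c(S-S_1)+C\theta S .
\end{equation}

\textit{Step III. The added electron.} The measure $\nu$ is radial, so $\int V\,d\nu=V(0)$. By Lemma~\ref{kernel} and \eqref{newton},
\[
v(\delta_y,L_i)\le(1+e_i)|y-x_i|^{-1},
\]
and $|y-x_i|\ge t_i/50$ wherever $e_i\ne0$. Newton's theorem then gives
\[
\int v(\delta_y,L_i)\,\nu(dy)\le\int\frac{\nu(dy)}{\max\{|y|,|x_i|\}}+C\theta\frac{W_i}{t_i}.
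\]
Let $x_i\in D$. The set $\{y:t(y)\le t_i/2\}$ has $\nu$-measure at least $c(t_i/\ell)^8$. For $y\in D$ in this set, $|x_i|^{-1}-|y|^{-1}\ge t_i/(2\ell^2)$. So the last integral is at most $|x_i|^{-1}-cW_i/t_i$. The same bound holds for $x_i\notin D$, where the last term is zero. The mean Coulomb energy of the added electron is thus at most
\begin{equation}\label{added}
-V(0)+\sum_i|x_i|^{-1}-cS_1+C\theta S_1 .
\end{equation}

We may use the same constant $c$ in \eqref{pairs} and \eqref{added}. For small $\theta$, \eqref{pairs} gives \eqref{gain0}, and the sum of \eqref{pairs} and \eqref{added} gives \eqref{gain1}.
\end{proof}

From now on $\theta$ is fixed, so $C_\theta$ is universal.

\subsection{The cost in kinetic energy and proof of Theorem~\ref{mainest}}

Put $G=W/t^2=t^8/\ell^{10}$. By \eqref{comp},
\[
\int b(y)^{-2}\one_{B_y^+}(x)\,\nu(dy)\le CG(x).
\]
For $f=\chi_y$ and for $f=\eta_y$ we have
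\[
|f(x+h)-f(x)|^2\le C|h|^2b(y)^{-2}\big(\one_{B_y^+}(x)+\one_{B_y^+}(x+h)\big).
\]
Moreover $G(x+h)\le CG(x)+C|h|^8\ell^{-10}$, $\int k_\alpha\le C$ and $\int|h|^8k_\alpha\le C\alpha^8$. Hence
\begin{equation}\label{locerr}
\int\big(\lambda_{\chi_y}(x)+\lambda_{\eta_y}(x)\big)\,\nu(dy)\le CG(x)+C\alpha^8\ell^{-10}.
\end{equation}
For $\alpha=0$ this bound follows directly from the bound on the gradients.

Next, for $y$ in a given cell, $B_y^+$ meets a bounded number of cells, all of comparable size. Therefore
\begin{equation}\label{packets}
\sum_iG(x_i)+\int\frac{(\mathcal N(B_y^+)+1)^{5/3}}{t(y)^2}\,\nu(dy)\le C\sum_Q\frac{W_Q}{t_Q^2}\big(k_Q^{5/3}+1\big).
\end{equation}
Young's inequality gives $k^{5/3}t^{-2}\le\varepsilon k^2t^{-1}+C_\varepsilon t^{-7}$ for every $\varepsilon>0$. By \eqref{cellsum}, the right side of \eqref{packets} is then at most $C\varepsilon S+C_\varepsilon(\ell^{-2}+\ell^{-7})$.

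We integrate Lemma~\ref{trial} against $\nu$, insert \eqref{locerr}, \eqref{packets} and Lemma~\ref{potlem}, and fix $\varepsilon$ small. For $a=1$ the result is
\[
E(n+1)\le\cE_n(\Psi)-\varphi_\Psi(0)-c\,\Ex_\Psi S+C\omega_n(\ell),
\]
which implies \eqref{pot}. For $a=0$ we use in addition that $S_1\le\varepsilon S+C_\varepsilon\ell^{-1}$, again by \eqref{cellsum}. This gives
\[
E(n)\le\cE_n(\Psi)-c\,\Ex_\Psi S+C\ell^{-1}+C\omega_n(\ell).
\]
Only a bounded number of cells meet $B(0,\ell/2)$, and on them $W_Q/t_Q\ge c/\ell$. So $S\ge c\ell^{-1}\mathcal N(B(0,\ell/2))^2$, and \eqref{count} follows. \qed

\section{Proofs of Theorems~\ref{main}, \ref{capthm}, \ref{radius} and \ref{sharp}}

\begin{proof}[Proof of Theorem~\ref{capthm}]
Let $\Psi\in\cQ_{N-1}$. The potential of the equilibrium measure $\mu_d$ equals $1/\capa(K_d)$ at the nuclei and is nowhere larger. Hence
\[
\int\varphi_\Psi\,d\mu_d\ge\frac{Z-(N-1)}{\capa(K_d)}.
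\]
On the support of $\mu_d$ we can apply \eqref{pot} with $\ell=d$. Taking the infimum over $\Psi$ gives the first claim. For \eqref{Rlaw} take $d=R^{2/3}$, and use $\capa(K_d)\le R+d$ and $N\alpha\le M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{capthm}, \eqref{omega} and $\capa(K_d)\le Md$,
\[
I(N)\ge\frac1{Md}-\frac C{d^2}\qquad\text{for }d\ge M.
\]
Choose $d$ to be a large universal multiple of $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{radius}]
We write $I=I(N)$ and $\rho=\rho_\Psi$. Steps II and III are a weighted estimate of Agmon type \cite{Ag}. Step I supplies the input that makes it uniform.

\textit{Step I. The potential far from the nuclei.} For $\Xi\in\cQ_{N-1}$ let $e(\Xi)=\cE_{N-1}(\Xi)-E(N)$. By Theorem~\ref{main}, $e(\Xi)\ge I\ge cM^{-2}$. Take $d=C_1M$ with a large universal $C_1\ge1$. Then \eqref{pot} and \eqref{omega} give $\varphi_\Xi\le2e(\Xi)$ on $\{\delta\ge d\}$.

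The function $\varphi_\Xi$ is subharmonic away from the nuclei and is at most $Z/\delta$. The maximum principle in $\{\delta>d\}$ therefore gives
\[
\varphi_\Xi(x)\le2e(\Xi)\sum_{j=1}^M\frac d{|x-R_j|}\le2e(\Xi)\frac{Md}{\delta(x)} .
\]
With $r_0=4Md=4C_1M^2$ we conclude that
\begin{equation}\label{far}
e(\Xi)-\varphi_\Xi(x)\ge I/2\qquad\text{for all }\Xi\in\cQ_{N-1}\text{ and }\delta(x)\ge r_0 .
\end{equation}

\textit{Step II. A weighted inequality.} Let $f$ be a bounded real Lipschitz function that vanishes on $\{\delta\le r_0\}$, and put $f_i=f(x_i)$. In both theories $\prod_ie^{sf_i^2}\Psi$ is a multiple of an element of $\cQ_N$. Differentiating its normalized energy at $s=0$ gives
\[
\sum_i\Real\big(f_i^2\Psi,(H_N-E(N))\Psi\big)=0,
\]
in the sense of forms. By \eqref{ims},
\[
\sum_i\big(f_i\Psi,(H_N-E(N))f_i\Psi\big)\le\int\lambda_f\,\rho .
\]
In the $i$-th term we drop $T_i\ge0$ and fix the position and spin of the $i$-th electron. As a function of the other variables, $\Psi$ is then a multiple of some $\Xi\in\cQ_{N-1}$. Applying \eqref{far}, we obtain
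\begin{equation}\label{agmon}
\frac I2\int f^2\rho\le\int\lambda_f\,\rho .
\end{equation}

\textit{Step III. Choice of the weight.} Let $\kappa=c_1/M$ with $0<c_1\le1/16$, let $\Lambda\ge1/\kappa$, and take
\[
f=\exp\big(\kappa\min\{(\delta-r_0)_+,\Lambda\}\big)-1 .
\]
Then $|f(x+h)-f(x)|\le\kappa|h|e^{\kappa|h|}(1+f(x))$, and the left side vanishes if $\delta(x)+|h|\le r_0$. For $\alpha>0$ the bound on $K_2$ gives
\[
\int e^{2\kappa|h|}k_\alpha(h)\,dh\le C,\qquad
\int_{|h|\ge r_0/2}e^{2\kappa|h|}k_\alpha(h)\,dh\le Ce^{-r_0/(8\alpha)}\le C\alpha .
\]
Let $A=\{r_0/2\le\delta\le r_0+1/\kappa\}$. Since $f\ge1$ where $\delta\ge r_0+1/\kappa$, and $f\le2$ on $A$, we get for all $0\le\alpha\le1$
\[
\lambda_f\le C\kappa^2\big(f^2+\one_A+\alpha\big).
\]
By Theorem~\ref{main} we can fix a universal $c_1$ such that $C\kappa^2\le I/4$. Then \eqref{agmon} yields
\[
\int f^2\rho\le\int_A\rho+\alpha N .
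\]
Here $\alpha N\le M$. The set $A$ is covered by at most $CM$ balls of radius $r_0/4$ with centers in $A$. By \eqref{count} with $\ell=r_0/2$, and by \eqref{omega}, the integral of $\rho$ over each of them is at most $C$. Hence $\int f^2\rho\le CM$. Letting $\Lambda\to\infty$, we find
\[
\int_{\delta\ge r}\rho\le CMe^{-2\kappa(r-r_0)}\qquad\text{for }r\ge r_0+1/\kappa .
\]
This is at most $e^{-\kappa r}$ once $r$ exceeds a large universal multiple of $M^2$.

\textit{Step IV. Atoms.} Let $M=1$. After Step III it remains to consider $r\le C$. If $r^3\le\alpha$, then $\int\rho\le Z\le\alpha^{-1}\le r^{-3}$. Otherwise we use dyadic shells $\{\ell\le\delta\le2\ell\}$ with $r\le\ell\le C$. Each is covered by a bounded number of balls of radius $\ell/2$ with centers in the shell. Since $N\alpha^8\le\alpha\le\ell^3$, \eqref{count} bounds the integral of $\rho$ over such a ball by $C\ell^{-3}$. Summing over the shells gives the claim.
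\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
The lower bounds are Theorem~\ref{main} and \eqref{Rlaw}.

For the upper bound in (2), take $M$ nuclei of charge $1/M$ that become equidistributed on the sphere of radius $R$ as $M\to\infty$. Then $V\to1/\max\{|x|,R\}$ in $L^2+L^\infty$. So $I(1)=-E(1)$ converges to a limit that is at most $1/R$.

For the upper bound in (1) we may assume that $M$ is large. Take $M$ nuclei of charge $z=2+\tau$ with $\tau=1/M$, so that $Z=2M+1$. Let $E_z(n)$ denote the energies of an atom of charge $z$. By the usual localization argument, as the mutual distances tend to infinity,
\[
E(n)\to\min\Big\{\sum_jE_z(n_j):\sum_jn_j=n\Big\}.
\]
Put $e(n)=E_z(n)-E_z(2)$ and $J=e(1)$. The limit of $E(2M)$ is at most $ME_z(2)$. It therefore suffices to show that
\begin{equation}\label{split}
\sum_je(n_j)\ge-C\tau^2\qquad\text{whenever }\sum_jn_j=2M+1 .
\end{equation}

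Since $E_z(2)\ge2E_z(1)$, we have $e(n)\ge J(2-n)$ for $n\le2$. By Lemmas~\ref{he3} and \ref{he4} there is a $\gamma>0$ such that, for small $\tau$, we have $\gamma\le J$ and
\[
e(n)\ge-(J-\gamma)(n-3)-C\tau^2\qquad\text{for }n\ge3 .
\]
Let $h=\sum_j(2-n_j)_+$, and let $p$ be the number of indices with $n_j\ge3$. Then $1\le p\le h+1$ and $\sum_j(n_j-3)_+=h+1-p\le h$. Hence
\[
\sum_je(n_j)\ge Jh-(J-\gamma)h-C\tau^2(h+1).
\]
This gives \eqref{split} as soon as $C\tau^2\le\gamma$.
\end{proof}

\appendix

\section{Atoms of charge close to two}

In this appendix $\alpha=0$, $q=2$, and we work in the many-body theory. We use two results.

The first is Lieb's bound \cite{L}: $E_z(n)=E_z(n-1)$ if $n\ge2z+1$.

The second is due to Liang \cite[Lemma 3.1, Theorem 3.2 and the decomposition following it]{Li}. For every $z$, $E_z(3)$ is the infimum of the energy over states with two spins up and one spin down. Let $z=2$ and let $\phi$ be the helium ground state. Then every such state $\psi\in H^1$ can be written as $\psi=a^*(f)\phi+\zeta$, where $a^*(f)$ creates a spin-up electron in an orbital $f\in H^1(\R^3)$, and
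\begin{equation}\label{liang}
\big(\psi,(H_3-E_2(2))\psi\big)\ge\tfrac1{200}\big(\|\nabla f\|^2+\|\zeta\|^2\big).
\end{equation}
In particular $E_2(3)=E_2(2)$.

\begin{lemma}\label{he3}
For small $\tau>0$ we have $E_{2+\tau}(3)\ge E_{2+\tau}(2)-C\tau^2$.
\end{lemma}

\begin{proof}
Let $\psi$ be as above and normalized. Let $w$ be the left side of \eqref{liang} and put $\xi=a^*(f)\phi$. Let $U=\sum_i|x_i|^{-1}$ and $u=(\phi,U\phi)$.

By Hardy's inequality and the exponential decay of $\phi$,
\[
\|a(f)\phi\|\le C\big\||x|^{-1}f\big\|\le C\|\nabla f\|\le C\sqrt w .
\]
Hence $\|f\|^2=\|\xi\|^2+\|a(f)\phi\|^2\le C(1+w)$. We have
\[
(U-u)\xi=a^*(|x|^{-1}f)\phi+a^*(f)(U-u)\phi .
\]
This shows that $\|(U-u)\xi\|\le C\sqrt{1+w}$. Since $(\phi,(U-u)\phi)=0$, the anticommutation relations also give
\[
(\xi,(U-u)\xi)=\big(\xi,a^*(|x|^{-1}f)\phi\big)-\big(a(f)\phi,a(f)(U-u)\phi\big)\le C\sqrt{w(1+w)} .
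\]
Finally $\|(U-u)\psi\|\le C\|\psi\|_{H^1}\le C\sqrt{1+w}$ and $\|\zeta\|\le C\sqrt w$. Writing $\psi=\xi+\zeta$, we conclude that
\[
(\psi,(U-u)\psi)\le C(\sqrt w+w).
\]
The energy of $\psi$ at charge $2+\tau$ is therefore at least
\[
E_2(2)-\tau u+w-C\tau(\sqrt w+w)\ge E_2(2)-\tau u-C\tau^2 .
\]
Using $\phi$ as a trial state gives $E_{2+\tau}(2)\le E_2(2)-\tau u$, and the claim follows.
\end{proof}

\begin{lemma}\label{he4}
There is a $\gamma>0$ such that, for $z$ close to $2$ and all $n\ge4$,
\[
E_z(n)-E_z(2)\ge-\big(E_z(1)-E_z(2)\big)+\gamma .
\]
\end{lemma}

\begin{proof}
By Lieb's bound, $E_z(n)=E_z(5)$ for $n\ge5$ and $z\le5/2$, and $E_2(5)=E_2(4)$. By continuity in $z$ it is enough to prove the strict inequality for $z=2$ and $n=4$.

Let $\epsilon_n(g)$ be the energy of $n$ electrons with nuclear charge one and the repulsion multiplied by $g$. It is concave in $g$, and $E_z(n)=z^2\epsilon_n(1/z)$. Put $\epsilon=\epsilon_2(\frac12)$. We have to show that $\epsilon_4(\frac12)>2\epsilon+\frac12$.

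Averaging over the four triples of electrons gives $\epsilon_4(\frac12)\ge\frac43\epsilon_3(\frac34)$. Liang's theorem gives $\epsilon_3(\frac12)=\epsilon$. Lieb's bound gives $\epsilon_3(1)=\epsilon_2(1)$ and $\epsilon_2(2)=-\frac12$. By concavity,
\[
\epsilon_2(1)\ge\tfrac23\epsilon-\tfrac16,\qquad
\epsilon_4(\tfrac12)\ge\tfrac23\big(\epsilon+\epsilon_2(1)\big)\ge\tfrac{10}9\epsilon-\tfrac19 .
\]
The last expression exceeds $2\epsilon+\frac12$ exactly when $\epsilon<-\frac{11}{16}$. This is the case, because the product of two exponential orbitals gives $\epsilon\le-(\frac{27}{32})^2$.
\end{proof}

\end{document}
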